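\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\A}{{\mathcal A}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\D}{{\mathfrak D}}
\newcommand{\R}{{\mathcal R}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\PM}{\ensuremath{{\rm C}_2{\rm MSO}}}
\newcommand{\Anc}{{\rm Anc}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Rectangle Forests and Order-Invariant Properties of Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every order-invariant first-order property of finite graphs is
definable in monadic second-order logic with a parity predicate. Only sets of
vertices are quantified, and the graphs are arbitrary. Earlier upper bounds
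of this kind assumed bounded degree, bounded width, or an excluded minor. The
proof rests on a structure theorem: on every finite structure over a binary
vocabulary, the logic can define a forest whose subtrees interact only through
a linearly ordered family of rectangles.
\end{abstract}

\section{Introduction}

A sentence is {\em order-invariant} if it refers to a linear order on the
domain and has the same truth value under every such order. Gurevich observed
that on finite structures, order-invariant sentences of first-order logic (FO)
define more than FO does, see \cite{Lib}. How much more is poorly understood.
The definition places them in existential second-order logic, by quantifying
over the order, and they are known to be Gaifman-local \cite{GS}. A basic open
question is whether they can be translated into {\em monadic} second-order
logic (MSO), or at least into its extension CMSO with modular counting.

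Positive answers are known on restricted classes. Benedikt and Segoufin
\cite{BS} proved containment in MSO on graphs of bounded degree and of bounded
treewidth. Elberfeld, Frickenschmidt and Grohe \cite{EFG} proved it on planar
graphs and, more generally, on graphs without a $K_{3,\ell}$ minor. On trees
\cite{BS} and on structures of bounded tree-depth \cite{EEH} the order can be
eliminated altogether. On graphs of bounded cliquewidth, containment in CMSO
follows from the recent definable decompositions of Siebertz \cite{Sie}.

There are two obstacles to treating all graphs. First, one cannot go through
order-invariant MSO. That logic equals CMSO on trees \cite{Cou96}, but Ganzow
and Rubin \cite{GR} showed that it is stronger in general. Second, one would
like to define the order, or as much of it as the symmetries of the graph
allow, with set quantifiers. Blumensath and Courcelle \cite{BC} studied this
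problem. Without quantifiers over sets of edges, their sufficient conditions
cover only special classes such as cographs.

Our contribution has two parts.
\begin{enumerate}
\item We introduce {\em rectangle forests}. We prove that MSO with a parity
predicate, denoted \PM, defines one on every finite structure whose relations
have arity at most two (Theorem \ref{thm:forest}).
\item We deduce that on these structures, every order-invariant FO sentence is
equivalent to a \PM\ sentence (Theorem \ref{thm:main}).
\end{enumerate}
This settles the CMSO form of the question for graphs, including directed and
colored ones. We do not remove the parity predicate, and we do not treat
relations of higher arity.

Several ingredients are adapted from earlier work. Depth-first forests are a
standard tool in Courcelle's work on MSO, e.g., \cite{Cou03}. The use of
linear algebra over $\mathbb F_2$ inside \PM\ comes from Courcelle and Oum
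\cite{CO}. Sorting components by their types is used in \cite{EEH}. Our
modules of bipartite graphs are the bimodules of \cite{FHMV}, and the
sequences in the appendix are a bipartite version of the chains of
\cite{CKOS}. The two external theorems that we need are stated in Section
\ref{sec:prelim}.

\paragraph{Organization.} Section \ref{sec:prelim} fixes terminology and
collects tools. Section \ref{sec:forests} introduces rectangle forests.
Section \ref{sec:main} derives the upper bound from their definability, which
is proved in Section \ref{sec:define}. One combinatorial verification is
deferred to the appendix.

\section{Preliminaries}\label{sec:prelim}

Structures are finite. Vocabularies are {\em binary}: they consist of finitely
many relation symbols of arity at most two. MSO quantifies over elements and
sets of elements, and \PM\ adds the atomic formula ``$|X|$ is even''. We write
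$(\A,\bar a)\equiv_q(\B,\bar b)$ if the two sides have the same {\em rank-$q$
type}, i.e., satisfy the same FO formulas of quantifier rank at most $q$. We
use Ehrenfeucht--Fra\"\i ss\'e games as in \cite{Lib}. An FO sentence
$\varphi$ with an extra symbol $<$ is {\em order-invariant over} a class $\D$
if, for each $\A\in\D$, its truth value in $(\A,<)$ is the same for all linear
orders $<$.

\paragraph{Definability.} {\em Definable} means definable in \PM\ with set
parameters, uniformly. That is, the formulas depend only on the vocabulary and
on the formulas defining the given data, while the values of the parameters
may depend on the structure. We may work in a fixed number of copies of the
domain. Reachability and least fixed points of monotone operators on sets are
expressible in the usual way. If a definable family is definably linearly
ordered, then its definable subfamilies can be compared {\em
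lexicographically}, by the least member of their symmetric difference.

A family of sets is {\em indexed} if it has the form $(H_i)_{i\in I}$, where
$I$ is a set of elements and the relation $v\in H_i$ is definable. A definable
family is {\em locally ordered} if one formula defines, for each element $v$,
a linear order on the members containing $v$.

\paragraph{Forests.} Forests are rooted and are given by their ancestor
relation. Every node is its own ancestor and its own sibling. We write
$\Anc(s)$ for the set of ancestors of $s$ and $T_s$ for its set of
descendants. The roots are siblings with a formal parent $\bot$, where
$\Anc(\bot)=\emptyset$.

\paragraph{Two known results.} Two sets {\em overlap} if they intersect and
neither contains the other. A family without overlapping members is {\em
laminar}.

\begin{theorem}[\cite{CGKKK}; without counting, \cite{CK}]\label{thm:laminar}
A \PM\ transduction maps each laminar family of nonempty subsets of $V$ that
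contains $V$ and all singletons to its inclusion tree, whose leaves are the
elements of $V$. In particular, every definable laminar family of nonempty
sets can be indexed.
\end{theorem}

We call the two sides of a bipartite graph its {\em rows} and {\em columns}.
The {\em complement} exchanges edges and non-edges between the sides, and its
components are the {\em co-components}. We also orient each pair of a row and
a column: from the row to the column if they are adjacent, and the other way
if not. Strong connectivity and strong components refer to this orientation.
Let $P_7$ be the path on seven vertices, and let $S_{1,2,3}$ consist of three
paths of lengths $1$, $2$, $3$ with a common end.

\begin{theorem}[Fouquet, Giakoumakis and Vanherpe \cite{FGV}]\label{thm:fgv}
A bipartite graph with at least two vertices and no induced $P_7$ or
$S_{1,2,3}$ is disconnected, has a disconnected complement, or is not strongly
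connected.
\end{theorem}

In \cite{FGV} the three cases are called the parallel, series and $K+S$
decompositions.

\paragraph{Three tools.} A {\em top} of a set $H$ in a forest is an element
$t\in H$ with $H\subseteq T_t$. A forest {\em fits} a family of sets if every
member has a top, and every non-root $w$ lies in a member whose top is the
parent of $w$.

\begin{lemma}\label{lem:tops}
Let $(H_i)_{i\in I}$ be an indexed family of nonempty subsets of $V$. Some
forest on $V$ fits it, and every forest that fits it is definable. In
particular, the family has a definable choice function.
\end{lemma}

\begin{proof}
For existence, use depth-first search. On reaching $v$, consider the sets that
contain $v$ and no element reached earlier. While one of them has an unreached
element $w$, make $w$ a child of $v$ and search from $w$. All these sets get
the top $v$. Start new trees until $V$ is exhausted.

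Now fix a fitting forest. Use parameters to color each node by the parity of
its depth, and each index $i$ by the color of the top of $H_i$. Say that $X$
{\em supports} $w$ if $X$ meets every $H_i\ni w$ whose color differs from that
of $w$. Let $X_v$ be the least set that contains every $w\ne v$ that it
supports. It suffices to show $X_v=V\setminus T_v$.

If $H_i\ni w$ differs from $w$ in color, its top is a proper ancestor of $w$.
So every $w\notin T_v$ belongs to $X_v$, by induction on depth. Conversely,
each $w\in T_v\setminus\{v\}$ lies in a set whose top is its parent. That set
has the other color and is contained in $T_v$. Hence $V\setminus T_v$ does not
support $w$.
\end{proof}

\begin{lemma}\label{lem:triangle}
Let $a_1,\dots,a_n$ be distinct elements, and likewise $b_1,\dots,b_n$. Let
$E$ be a definable relation with $E(a_i,b_i)$ for all $i$ and
$\neg E(a_j,b_i)$ for $j<i$. Then the map $a_i\mapsto b_i$ is definable.
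\end{lemma}

\begin{proof}
Take the sets of the $a$'s and of the $b$'s as parameters, and view $E$ as a
bipartite graph between them. Fix $a_i$. Repeatedly delete an element
$a_j\neq a_i$ that is the only remaining neighbor of some $b_l$. The deleted
set is a least fixed point, so it is definable from $a_i$.

By induction, every deletion has $l=j$. Otherwise $a_l$ was deleted earlier,
by means of $b_l$, and this left $b_l$ without neighbors. All $a_j$ with $j>i$
are eventually deleted. So in the end $a_i$ is the only neighbor of $b_i$. No
other $b_l$ has this property, since it either retains $a_l$ or has no
neighbor.
\end{proof}

\begin{lemma}\label{lem:ties}
In a definable forest on $V$, let $A(u)\ni u$ be ancestor-closed sets,
definable from $u\in V$. Suppose that every set of siblings in $A(u)$ carries
a linear preorder, definable from $u$, with classes of size at most $7$. Then
$A(u)$ has a linear order definable from $u$.
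\end{lemma}

\begin{proof}
Take a second forest $F'$ that fits the sets $H_s=\{u\mid s\in A(u)\}$, and
let $\tau(s)$ be the top of $H_s$. Thus $s\in A(\tau(s))$. Enumerate each
class of each preorder, and color $s$ by its position in its class for the
preorder of $\tau(s)$.

For siblings $s,s'\in A(u)$, both $\tau(s)$ and $\tau(s')$ are $F'$-ancestors
of $u$. Compare $s$ and $s'$ first by these ancestors. If they coincide, use
the preorder of $\tau(s)$, and then the colors. This orders siblings linearly,
and the preorder traversal orders $A(u)$.
\end{proof}

\section{Rectangle Forests}\label{sec:forests}

A {\em rectangle} is a product $X\times Y$ of nonempty sets of elements. Its
{\em sides} are $X$ and $Y$, and its {\em support} is $X\cup Y$. A family of
rectangles {\em controls} a binary relation $R$ if any two pairs that lie in
exactly the same rectangles are both in $R$ or both outside $R$.

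\begin{definition}
A {\em rectangle forest} of $\A$ consists of:
\begin{enumerate}
\item a forest on the domain of $\A$;
\item a family of rectangles that controls every binary relation of $\A$;
\item an assignment of each rectangle to a node $t$ such that its support is
contained in $T_t$;
\item for each node, a linear order on the rectangles assigned to it.
\end{enumerate}
\end{definition}

A node may have arbitrarily many rectangles. Every structure has a rectangle
forest, for instance one whose forest is a path. The content of the next
theorem is definability.

\begin{theorem}\label{thm:forest}
Every structure over a binary vocabulary has a definable rectangle forest.
\end{theorem}

We prove it in Section \ref{sec:define}. Here we record two basic properties.
A {\em sibling preorder} relates only siblings, and is a linear preorder on the
children of each node and of $\bot$. Let $\B$ be an expansion of $\A$ by the
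ancestor relation and finitely many sibling preorders. For a node $s$, let
$\B[s]$ be the substructure on $T_s$, expanded by a constant for $s$ and by a
unary predicate for each side of each rectangle assigned to a proper ancestor
of $s$. The number of these predicates is unbounded, but they are linearly
ordered, and siblings have the same ones.

\begin{lemma}\label{lem:sort}
If the rectangle forest and $\B$ are definable, then for each $q$ there is a
definable sibling preorder in which siblings $s,s'$ are equivalent iff
$\B[s]\equiv_q\B[s']$.
\end{lemma}

\begin{proof}
By induction on $r$, we define for each tuple length a linear order on the
rank-$r$ types of the structures $(\B[s],\bar a)$, where $s$ ranges over a set
of siblings. For $r=0$, first compare the atomic types without the new
predicates, of which there are boundedly many. Then compare, coordinate by
coordinate and lexicographically, the sets of new predicates that hold. A
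rank-$(r+1)$ type amounts to the set of rank-$r$ types of the extensions of
$\bar a$ by one element of $T_s$. Compare these sets lexicographically.
\end{proof}

\begin{lemma}\label{lem:swap}
Let $s,s'$ be siblings that are equivalent in all sibling preorders of $\B$,
with $\B[s]\equiv_q\B[s']$. If no element of $\bar b$ lies in
$T_s\cup T_{s'}$, then $(\B,\bar b,s)\equiv_q(\B,\bar b,s')$.
\end{lemma}

\begin{proof}
Assume $s\ne s'$. The duplicator plays two copies of a winning strategy for
$\B[s]$ and $\B[s']$, answering moves in $T_s$ in $T_{s'}$ and conversely.
Elsewhere the duplicator copies the move. Consider a pebbled pair $(u,v)$
whose elements lie in different ones of these three regions. A rectangle
containing $(u,v)$ is assigned to a common ancestor of $u$ and $v$, hence to a
proper ancestor of $s$. The same holds for the answering pair. The strategies
preserve the sides of these rectangles, so both pairs lie in the same
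rectangles and satisfy the same relations of $\A$. The ancestor relation and
the sibling preorders are preserved because $s$ and $s'$ answer each other and
are equivalent in every preorder.
\end{proof}

\section{The Upper Bound from Rectangle Forests}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $\D$ be any class of finite structures over a binary vocabulary. Every FO
sentence that is order-invariant over $\D$ is equivalent over $\D$ to a \PM\
sentence.
\end{theorem}

We sort siblings by their types $k$ times, and show that the remaining freedom
in the order is invisible to formulas of rank $k$.

Fix $k\ge1$ and put $m=2^k$. We use numbers $0=p_0<p_1<\dots<p_k$, where
$p_j\ge p_{j-1}+2$ is sufficiently large in terms of $k$. Given a rectangle
forest of $\A$, let $\A_0$ be $\A$ with the ancestor relation, and let
$\preceq_0$ make all siblings equivalent. For $j=1,\dots,k$ do the following.
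\begin{enumerate}
\item Let $\sqsubseteq_j$ refine $\preceq_{j-1}$ by splitting each class
according to the rank-$(p_{j-1}+1)$ type of $\A_{j-1}[s]$. Its classes are
the {\em $j$-blocks}.
\item Let $\preceq_j$ refine $\sqsubseteq_j$ as follows. A block with at most
$2m$ elements is split into singletons. A larger block is split into $m$
singletons, one middle class, and $m$ more singletons, in this order.
\item Put $\A_j=(\A_{j-1},\sqsubseteq_j,\preceq_j)$.
\end{enumerate}
Call any resulting $\A_k$ a {\em sorted expansion} of $\A$. A linear order is
{\em compatible} with it if it is the preorder traversal of the forest for
some linear order of siblings that refines $\preceq_k$.

\begin{lemma}\label{lem:game}
If $\A_k\equiv_{p_k}\B_k$ are sorted expansions of $\A$ and $\B$, then
$(\A,<)\equiv_k(\B,<')$ for all compatible orders $<$ and $<'$.
\end{lemma}

We first derive Theorem \ref{thm:main}. Let $\varphi$ have quantifier rank at
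most $k$. By Theorem \ref{thm:forest} and Lemma \ref{lem:sort}, fixed formulas
define a sorted expansion of every structure, with $2m$ parameters marking the
singletons at each stage. It is expressible in \PM\ that given parameter
values do yield a rectangle forest and a sorted expansion. Let $\Theta$ be the
finite set of rank-$p_k$ types of sorted expansions of those structures in
$\D$ that satisfy $\varphi$. The required sentence says that some parameters
yield a sorted expansion whose type is in $\Theta$. It is correct by Lemma
\ref{lem:game} and the invariance of $\varphi$.

\begin{proof}[Proof of Lemma \ref{lem:game}]
Two integers {\em agree up to} $n$ if they are equal, both at least $n$, or
both at most $-n$. The {\em distance} between two siblings is the signed
difference of their positions in the sibling order. Two incomparable nodes have
a unique pair of distinct sibling ancestors, and their distance is defined as
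the distance of this pair. With $j$ rounds left, the duplicator maintains:
\begin{enumerate}
\item[(i)] $(\A_j,\bar a)\equiv_{p_j}(\B_j,\bar b)$;
\item[(ii)] the distances of corresponding incomparable pairs in $\bar a$ and
$\bar b$ agree up to $2^j$.
\end{enumerate}
For $j=0$ these conditions give a partial isomorphism of the ordered
structures.

Let $j\ge1$, and suppose by symmetry that the spoiler picks $a$ in $\A$. If
$a$ is an ancestor of an element of $\bar a$, no new pair of sibling ancestors
arises, and the duplicator answers by (i). Otherwise let $s$ be the highest
ancestor of $a$ that is not an ancestor of an element of $\bar a$. Call a
sibling of $s$ {\em old} if it is an ancestor of an element of $\bar a$. The
only new distances are those from $s$ to its old siblings.

By (i), choose $s''$ with
$(\A_j,\bar a,s)\equiv_{p_j-1}(\B_j,\bar b,s'')$. Up to the threshold $m$, FO
formulas over $\A_j$ can count the siblings between two $j$-blocks, and also
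the elements before and after a node in its $j$-block. The latter is possible
because of the singleton classes of $\preceq_j$. Since $p_j$ is large, the old
siblings of $s$ and $s''$ correspond, $s''$ is not old, and the order of the
blocks and all these counts agree up to $m$.

Add a sentinel at each end of the $j$-blocks of $s$ and $s''$. The distances
among the sentinels and the old siblings in these two blocks agree up to
$2^j$. The usual strategy on linear orders \cite{Lib} gives a node $s'$ in the
block of $s''$ whose distances to all of them agree with those of $s$ up to
$2^{j-1}$. In particular, $s'$ is not old. The distance to an old sibling in
another block is, up to sign, the sum of the distance to a sentinel and two of
the counts above. So it also agrees up to $2^{j-1}$.

Lemma \ref{lem:swap}, applied to $s'$ and $s''$ in $\B_{j-1}$, now gives
\[
(\A_{j-1},\bar a,s)\equiv_{p_{j-1}+1}(\B_{j-1},\bar b,s'')
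\equiv_{p_{j-1}+1}(\B_{j-1},\bar b,s').
\]
The duplicator uses this equivalence to answer $a$ by some $b\in T_{s'}$. This
restores (i) and (ii).
\end{proof}

\section{Defining Rectangle Forests}\label{sec:define}

Theorem \ref{thm:forest} follows from two lemmas. A definable family of
rectangles is {\em locally ordered} if, definably in $v$, the rectangles whose
support contains $v$ are linearly ordered.

\begin{lemma}\label{lem:cover}
Every definable binary relation is controlled by a definable, locally ordered
family of rectangles.
\end{lemma}

\begin{lemma}\label{lem:choice}
Every definable, locally ordered family of nonempty sets has a definable
choice function.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:forest}]
Take the union of the families given by Lemma \ref{lem:cover} for the binary
relations of $\A$. It is locally ordered, and so is the family of its
supports. By Lemma \ref{lem:choice}, choose a representative in the support of
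each rectangle. For each representative $r$, let $H_r$ be the union of the
supports of the rectangles that it represents. Take a definable forest that
fits $(H_r)$, and assign the rectangles represented by $r$ to the top of
$H_r$.

If $t$ is the top of $H_r$, then some rectangle represented by $r$ has $t$ in
its support. So we can order these representatives $r$ by the least such
rectangle in the local order at $t$. Rectangles with the same representative
$r$ are compared by the local order at $r$.
\end{proof}

Both lemmas rely on one construction, which we present abstractly.

\paragraph{Splitting systems.} Consider a definable family of {\em tight}
subsets of $V$, each with at least two elements, and a definable relation
``$y$ {\em splits} $X$'' that implies $y\notin X$. A set $Y\subseteq X$ {\em
generates} $X$ if $X$ is obtained from $Y$ by repeatedly adding an element
that splits the current set. A {\em gadget} is a tight set with at most $27$
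elements. A sequence $\Gamma_1,\dots,\Gamma_n$ of disjoint gadgets is {\em
clean} if no element of $\Gamma_j$ splits $\Gamma_i$ for $j<i$. We have a {\em
splitting system} if the following hold.
\begin{enumerate}
\item[(S1)] If $y$ splits $X$, then $y$ splits every superset of $X$ that does
not contain $y$.
\item[(S2)] The union of two intersecting tight sets is tight. If $y$ splits a
tight set $X$, then $X\cup\{y\}$ is tight.
\item[(S3)] If two tight sets overlap, then an element of one splits the
other.
\item[(S4)] Every tight set is generated by a tight subset with at most $7$
elements.
\item[(S5)] If $y$ splits a tight set $X$, then $y$ splits a gadget contained
in $X$.
\item[(S6)] The set of gadgets of any clean sequence is definable.
\end{enumerate}

Given a forest and an ancestor-closed set $S$, the {\em petals} of $S$ are the
maximal subtrees disjoint from $S$. Let $X\subseteq V\setminus S$ be tight. A
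petal $D$ {\em owns} $X$ if it meets $X$ and no element of $D\cap X$ splits a
tight subset of $X\setminus D$. We write $X^\circ$ for $X$ with all its owners
removed.

\begin{lemma}\label{lem:owners}
Every splitting system has a definable forest with the following property. If
$S$ is ancestor-closed, and $X\subseteq V\setminus S$ is tight and is split by
no element of $S$, then $X$ has at least one and at most seven owners.
\end{lemma}

\begin{proof}
We place the elements in the forest one at a time. While an element is
unplaced, make it a root and visit it. To {\em visit} $y$, repeat the
following as long as there is a gadget $\Gamma=\{g_1,\dots,g_l\}$ of unplaced
elements that is split by $y$ and by no proper ancestor of $y$.
\begin{enumerate}
\item {\em Open} $\Gamma$: place $g_1$ as a child of $y$, and each $g_{i+1}$
as a child of $g_i$.
\item Visit $g_l,\dots,g_1$, in this order.
\item While some unplaced $w$ splits $\Gamma$, place $w$ as a child of $y$ and
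visit it. Then {\em close} $\Gamma$.
\end{enumerate}

We first observe that
\begin{equation}\label{eq:first}
\text{no element placed before $y$ splits a gadget opened at $y$.}
\end{equation}
Otherwise, let $w$ be the first placed element that splits this gadget. It is
not an ancestor of $y$, so its visit has ended. At that time the gadget was
unplaced, and was split by $w$ and by no proper ancestor of $w$. So the visit
could not have ended.

\smallskip\noindent{\em Definability.} Color the gadgets with two colors, so
that a gadget opened at an element of $\Gamma$ differs in color from $\Gamma$.
List the gadgets of one color by decreasing closing time. We claim that this
sequence is clean. Suppose that $\Gamma$ closes after $\Gamma'$. If $\Gamma$
opens after $\Gamma'$ closes, then by step 3 none of its elements splits
$\Gamma'$. Otherwise $\Gamma'$ is opened, at some $y'$, while $\Gamma$ is
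open. The colors give $y'\notin\Gamma$. So all of $\Gamma$ is placed before
$y'$, and \eqref{eq:first} applies.

By (S6) the gadgets are definable, and parameters give the enumeration of each
of them. Consider the indexed family consisting of all pairs
$\{g_i,g_{i+1}\}$ and, for each $\Gamma$, the set of elements that belong to
$\Gamma$ or split it. If $\Gamma$ is opened at $y$, then the latter set has
top $y$: by \eqref{eq:first} and step 3, its other elements are placed after
$y$ and before the visit of $y$ ends. Hence the forest fits this family, and
it is definable by Lemma \ref{lem:tops}.

\smallskip\noindent{\em Owners.} The petals of $S$ are linearly ordered in
time: all visits in one end before any element of the next is placed. Let $D$
be the first petal that meets $X$. Suppose that an element of $D$ splits a
tight set $Y\subseteq X\setminus D$, and let $y$ be the first placed element
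that splits $Y$. By (S1) we have $y\notin S$, so $y$ lies in $D$ or in an
earlier petal. Thus $Y$ is unplaced when the visit of $y$ ends. By (S5), $y$
splits a gadget in $Y$, and by (S1) no proper ancestor of $y$ splits that
gadget. This is a contradiction, so $D$ owns $X$.

Finally, take a generating subset of $X$ as in (S4). Let $D$ be a petal that
meets $X$ but misses this subset. The first element of $D$ that is added in
the generation splits a subset of $X\setminus D$, which is tight by (S2). So
every owner meets the generating subset.
\end{proof}

A {\em module} of a set $K$ is a subset that is split by no element of $K$.

\begin{lemma}\label{lem:modules}
In the forest of Lemma \ref{lem:owners}, let $S$ be ancestor-closed, and let
$K\subseteq V\setminus S$ be split by no element of $S$.
\begin{enumerate}
\item The tight modules of $K$ form a laminar family, which includes the
maximal tight subsets of $K$.
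\item If $M$ is a tight module of $K$, then every maximal tight subset of
$M^\circ$ is a tight module of $K$ properly contained in $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows from (S3) and (S2). A maximal tight subset of $M^\circ$
is not split from $K\setminus M$ by (S1), not from $M\setminus M^\circ$ by the
definition of owners, and not from $M^\circ$ by (S2). The containment is proper
because $M$ has an owner.
\end{proof}

\paragraph{Proof of Lemma \ref{lem:cover}.} View the relation as a bipartite
graph whose rows and columns are two copies of the domain, and let $V$ be its
vertex set. A vertex $y\notin X$ {\em splits} $X$ if, among the vertices of
$X$ on the other side, it has both a neighbor and a non-neighbor. A set $X$
with $|X|\ge2$ is {\em tight} if the induced graph is connected, has a
connected complement, and is strongly connected.

\begin{claim}\label{cl:axioms}
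These notions satisfy {\rm(S1)--(S5)}. In {\rm(S4)}, the generating subset can
be chosen to induce $P_7$ or $S_{1,2,3}$.
\end{claim}

The proof is purely combinatorial and is given in the appendix.

\begin{claim}\label{cl:decode}
These notions satisfy {\rm(S6)}.
\end{claim}

\begin{proof}
Subsequences of clean sequences are clean, so we may assume that all gadgets
are copies of one bipartite graph. Call the vertices of that graph {\em
roles}, and mark each role by a parameter. Two roles are {\em linked} if the
bijection that matches their occurrences within each gadget is definable. This
is an equivalence relation, and we must link all roles. We use two rules.

\smallskip\noindent{\em Rule A. If a role splits a set of linked roles, then it
is linked to them.} The element with that role in $\Gamma_i$ splits the
corresponding subset of $\Gamma_i$, and the one in $\Gamma_j$ does not for
$j<i$. So Lemma \ref{lem:triangle} applies.

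\smallskip\noindent{\em Rule B. Let $(u,v,w;x,y)$ be distinct roles, with
$u,v,w$ on one side and $x,y$ on the other. Suppose that $u$ and $v$ are
adjacent to $x$ but not to $y$, and $w$ is adjacent to $y$ but not to $x$.
Then $u$ and $v$ are linked.}

Write $u_i,v_i,\dots$ for the occurrences in $\Gamma_i$. Identify $u_i$,
$v_i$, $w_i$ with their adjacency vectors over $\mathbb F_2$ on
$x_1,y_1,\dots,x_n,y_n$. Let $e_j$ be the indicator vector of $\{x_j,y_j\}$.
Since the sequence is clean, $d_i=u_i+w_i$ vanishes on $\{x_j,y_j\}$ for
$j<i$, equals $1$ on $\{x_i,y_i\}$, and is constant on $\{x_j,y_j\}$ for
$j>i$. Therefore $d_i,\dots,d_n$ are independent and span the same space as
$e_i,\dots,e_n$.

The $2n$ vectors $u_i,w_i$ form a basis. To see this, suppose that a nonempty
subfamily sums to zero. As the $d_i$ are independent, there is a last $i$ for
which it contains exactly one of $u_i,w_i$. Add the coordinates $x_i$ and
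$y_i$ of the sum. The vectors with index $j<i$ contribute $0$, the sums $d_j$
with $j>i$ contribute $0$, and the vector with index $i$ contributes $1$. This
is a contradiction.

Now $v_i+u_i$ vanishes on $\{x_j,y_j\}$ for $j\le i$ and is constant on it for
$j>i$. So it is a sum of vectors $d_j$ with $j>i$. Hence the expansion of
$v_i$ in the basis contains $u_i$, and contains no $u_j$ with $j<i$. Occurrence
in this expansion is definable, since a vanishing sum over $\mathbb F_2$ is a
parity condition on each coordinate. Rule B follows from Lemma
\ref{lem:triangle}.

\smallskip
By Claim \ref{cl:axioms} and Rule A, it suffices to link the roles of an
induced $P_7$ or $S_{1,2,3}$. For a path $a_1b_1a_2b_2a_3b_3a_4$, apply Rule B
to $(a_1,a_2,a_4;b_1,b_3)$ and to $(a_3,a_4,a_1;b_3,b_1)$. Then $b_2$ splits
both $\{a_1,a_2\}$ and $\{a_3,a_4\}$, and $b_1,b_3$ split $\{a_1,a_4\}$. For
$S_{1,2,3}$ with paths $cp$, $cqq'$ and $crr'r''$, apply Rule B to
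$(c,q',r';q,r'')$. Then $p,r$ split $\{c,q'\}$, next $r'$ splits $\{p,r\}$,
and finally $q,r''$ split $\{c,r'\}$.
\end{proof}

The next claim handles pairs that lie in no tight set. From here on, rectangles
are products of a set of rows and a set of columns.

\begin{claim}\label{cl:region}
For each $Z\subseteq V$ containing a row and a column there is a locally
ordered family $\R(Z)$ of rectangles, with the family and its local orders
definable from $Z$ without further parameters, such that:
\begin{enumerate}
\item $\R(Z)$ contains the {\em full rectangle} of $Z$, the product of its rows
and its columns;
\item if a row $u\in Z$ and a column $x\in Z$ lie in no common tight subset of
$Z$, then every pair that lies in the same members of $\R(Z)$ as $(u,x)$ has
the same adjacency as $(u,x)$.
\end{enumerate}
\end{claim}

\begin{proof}
For $C\subseteq V$ and a column $x\in C$, let $R_x$ be the set of rows of $C$
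that are not reachable from $x$ in the orientation of $C$. They are all
adjacent to $x$. The sets $R_x$ form a chain. Indeed, if
$a\in R_x\setminus R_{x'}$ and $b\in R_{x'}\setminus R_x$, then a directed
walk leads from $x'$ through $a$ and $x$ to $b$, which is impossible. So the
nonempty products
\[
R_x\times\{x'\in C\mid R_x\subseteq R_{x'}\}
\]
are linearly ordered. They consist of edges, and they cover all edges between
different strong components of $C$. The complement gives such rectangles for
the non-edges. Call all of these the {\em homogeneous rectangles} of $C$.

Consider the strongly connected modules of $Z$ with at least two elements, and
let $\N$ consist of those that overlap no other one. This family is laminar.
Let $C$ range over $Z$, the members of $\N$, and the components and
co-components of members of $\N$. Let $\R(Z)$ consist of the full and the
homogeneous rectangles of these sets $C$. The members of $\N$ containing a
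given vertex form a chain, so $\R(Z)$ is locally ordered.

A strong component of any set is a module of that set, since a vertex that
splits it has an arc into it and an arc from it. So the strong components of
$Z$ with at least two elements belong to $\N$. We also have:
\begin{quote}
$(*)$ If $Y\in\N$, $C$ is a component or co-component of $Y$, and $Q$ is a
strong component of $C$ with $|Q|\ge2$, then $Q\in\N$.
\end{quote}
By symmetry let $C$ be a component. The set $Q$ is a module of $C$, hence of
$Y$ and of $Z$. Suppose that a strongly connected module $B$ overlaps $Q$. It
does not overlap $Y$, so $B\subseteq Y$. Also $B\not\subseteq C$, as $Q$ is a
strong component of $C$. Every vertex of $B$ has a neighbor in $B$, so
$B\setminus C$ contains a row and a column. Hence a vertex of $C\setminus B$
with a neighbor in $B$ would split $B$. Since $C$ is connected, we get
$Q\subseteq C\subseteq B$, a contradiction. This proves $(*)$.

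Now let $u,x$ be as in the claim, and start with $C=Z$. If they lie in
different strong components of $C$, a homogeneous rectangle determines their
adjacency. Otherwise their strong component $Q$ belongs to $\N$. It is not
tight, so it has several components or several co-components, say components.
If $u$ and $x$ lie in different ones, then $(u,x)$ is in the full rectangle of
$Q$ and in that of no component, and all such pairs are non-edges. Otherwise we
repeat the argument, using $(*)$, with the smaller component that contains
both.
\end{proof}

Fix the forest of Lemma \ref{lem:owners}. For $t,t'\in V\cup\{\bot\}$ put
$S=\Anc(t)\cup\Anc(t')$. Partition the rows outside $S$, and the columns
outside $S$, by their neighborhoods in $S$. A {\em $(t,t')$-block} is the
union $K$ of a class of rows and a class of columns. No element of $S$ splits
it. The {\em regions} of $K$ are $K$ itself and the sets $M^\circ$, where $M$
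is a tight module of $K$ and owners are taken among the petals of $S$.

The set $S$ has a definable linear order. So the $(t,t')$-blocks containing a
given vertex are ordered, lexicographically, by the neighborhood of their other
side. By Lemma \ref{lem:modules}, the tight modules of $K$ containing a given
vertex form a chain. This also orders the regions containing that vertex.

A node $s$ with parent $t'$ is {\em critical} for a vertex $u$ if there are
$t\in\Anc(u)\cup\{\bot\}$, a $(t,t')$-block $K$, and a tight module $M\ni u$
of $K$, such that $T_s$ is a petal that owns $M$. Let $A(u)$ be the set of
nodes all of whose ancestors are ancestors of $u$ or critical for $u$. For
fixed $u$ and $t'$, the triples $(t,K,M)$ are linearly ordered, and each
witnesses at most seven nodes $s$. Preorder the children of $t'$ in $A(u)$ by
putting the ancestor of $u$ first, if there is one, and comparing the others
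by their least witnesses. By Lemma \ref{lem:ties}, $A(u)$ has a linear order
definable from $u$.

Adjoin $\bot$ to each $A(u)$, and regard it as an ancestor of every vertex. Our
family consists of the following rectangles, whenever they are nonempty.
\begin{enumerate}
\item[(a)] For each row $u$, the edges and, separately, the non-edges in
$\{u\}\times\{x\mid u\in A(x)\}$. Symmetrically for each column.
\item[(b)] For all $t,t'$ and each region $Z$ of a $(t,t')$-block, the
intersections of the members of $\R(Z)$ with
\[
W_{t,t'}=\{u\mid t\text{ is an ancestor of }u,\ t'\in A(u)\}\times
\{x\mid t'\text{ is an ancestor of }x,\ t\in A(x)\}.
\]
\end{enumerate}
This family is locally ordered. At a row $u$, a rectangle of kind (a) is
specified by a member of $A(u)$ and one bit. A rectangle of kind (b) is
specified by an ancestor $t$ of $u$, a node $t'\in A(u)$, a block and a region
$Z$ containing $u$, and a member of $\R(Z)$ at $u$. Each of these ranges over
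a definably ordered set, so we can compare rectangles by their least
specifications. Columns are symmetric.

It remains to show that the family controls adjacency. Let $u$ be a row and
$x$ a column. If $u\in A(x)$ or $x\in A(u)$, a rectangle of kind (a)
determines their adjacency. Otherwise let $t$ be the deepest ancestor of $u$
in $A(x)$, and $t'$ the deepest ancestor of $x$ in $A(u)$. Then
$(u,x)\in W_{t,t'}$ and $S\subseteq A(u)\cap A(x)$. So $u$ and $x$ lie in a
$(t,t')$-block $K$.

We find a region $Z$ of $K$ that contains $u$ and $x$, but has no tight subset
containing both. If no tight module of $K$ contains both, take $Z=K$; this
works by Lemma \ref{lem:modules}(1). Otherwise let $M$ be the least such
module. The petal of $u$ is $T_s$ for a child $s$ of $t$. If it owned $M$,
then $s$ would be critical for $x$ and would belong to $A(x)$, contrary to the
choice of $t$. Symmetrically, the petal of $x$ does not own $M$. So
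$u,x\in M^\circ$, and $Z=M^\circ$ works by Lemma \ref{lem:modules}(2) and the
minimality of $M$.

Consider a pair that lies in the same rectangles as $(u,x)$. It belongs to
$W_{t,t'}$, because $\R(Z)$ includes the full rectangle of $Z$. So it lies in
the same members of $\R(Z)$ as $(u,x)$, and by Claim \ref{cl:region} it has
the same adjacency. Finally, identify the two copies of the domain,
concatenating the two local orders at each element. This proves Lemma
\ref{lem:cover}. \qed

\paragraph{Proof of Lemma \ref{lem:choice}.} Call the members of the family
{\em cells}, and let $V$ be the ground set. We shall find inside each cell a
member of one definable laminar family.

A cell $c$ {\em cuts} $X$ if its {\em trace} $c\cap X$ is nonempty and
different from $X$. An element $y\notin X$ {\em splits} $X$ if some cell
containing $y$ cuts $X$. A set $X$ with $|X|\ge2$ is {\em tight} if the traces
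of the cells that cut it form a connected hypergraph on $X$.

\begin{claim}
This is a splitting system.
\end{claim}

\begin{proof}
A cell that cuts $X$ cuts every superset of $X$. This gives (S1) and (S2).

For (S3), let the tight sets $X$ and $Y$ overlap. Some cell $c$ cuts $Y$ and
meets both $X\cap Y$ and $Y\setminus X$. If $c$ cuts $X$, then an element of
$Y\setminus X$ splits $X$. Otherwise $c\supseteq X$, and the elements of
$X\setminus Y$ split $Y$.

For (S4), let $X$ be tight, and let $e$ be maximal among the traces of cells
that cut $X$. By connectivity and maximality, another such trace $e'$ overlaps
$e$. Choose $a\in e\setminus e'$, $b\in e\cap e'$ and $d\in e'\setminus e$.
Then $\{a,b,d\}$ is tight, and it is split by every other element of $e$. Let
$Y$ be its closure in $X$ under adding splitting elements, so that
$Y\supsetneq e$. If $Y\ne X$, some cell cuts $X$ and meets both $Y$ and
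$X\setminus Y$. It cannot cut $Y$, so it contains $Y$. This contradicts the
maximality of $e$.

For (S5), let a cell $c\ni y$ cut $X$. Some maximal trace $e$ as above contains
elements $p\in c$ and $p'\notin c$. Then $\{a,b,d,p,p'\}$ is tight and is
split by $y$.

For (S6), enumerate each gadget $\Gamma_i$ in order of generation, starting
with a triple $a_i,b_i,d_i$ as above, and mark the positions by parameters. In
a clean sequence, a cell can cut only the first gadget that it meets. Call a
cell {\em even} if it contains an even number of the elements
$a_1,b_1,\dots,a_n,b_n$. As it cuts at most one gadget, an even cell contains
$a_i$ iff it contains $b_i$, for every $i$. Moreover, some cell contains $a_i$
and $b_i$ but not $d_i$. That cell is even and misses all earlier gadgets. So
$a_i$ and $b_j$ lie in the same even cells iff $i=j$. In the same way we match
$b_i$ with $d_i$. The remaining positions are matched by Rule A from the proof
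of Claim \ref{cl:decode}, treating gadgets of each size separately.
\end{proof}

Fix the forest of Lemma \ref{lem:owners} for this system. For
$t\in V\cup\{\bot\}$, the cells that meet $\Anc(t)$ are definably ordered:
first by the highest ancestor of $t$ that they contain, and then by the local
order there. Partition the proper descendants of $t$ by membership in these
cells, and call the parts the {\em $t$-classes}. They are ordered
lexicographically, and no element of $\Anc(t)$ splits one of them. For a tight
subset $X$ of a $t$-class, owners and $X^\circ$ refer to $S=\Anc(t)$. The
owners are thus subtrees $T_s$ for children $s$ of $t$.

We define a tree of {\em zones}, which are pairs $(t,Z)$. The root is
$(\bot,V)$. If $(t,Z)$ is a zone and $X$ is a maximal tight subset of $Z$,
call $(t,X)$ {\em active}. Its {\em parts} are those of the following pairs
whose set is nonempty:
\begin{itemize}
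\item $(t,X^\circ)$;
\item $(s,X\cap\{s\})$ and $(s,X\cap K')$, for each owner $T_s$ of $X$ and
each $s$-class $K'$.
\end{itemize}
They partition $X$. The children of $(t,Z)$ are the parts of all these pairs
$(t,X)$. The set of a zone $(t,Z)$ is a singleton or lies in a $t$-class, so
the definition makes sense. Along a branch, each step shrinks the set or
deepens the node, so the tree is finite.

\begin{claim}\label{cl:zones}
The tree of zones is definable, and the parts of each active pair have a
definable linear order.
\end{claim}

\begin{proof}
We show that $(t,X)$ is active iff $X$ can be reached from a maximal tight
subset of a $t$-class by repeatedly passing from a set $Y$ to a maximal tight
subset of $Y^\circ$. For $t=\bot$ this is the definition. Assume it for $t$,
and let $s$ be a child of $t$. It suffices to prove that every tight subset
$Y$ of an $s$-class $K'$ lies in a zone $(s,X\cap K')$ with $(t,X)$ active.
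For then these zones and the $s$-classes have the same maximal tight subsets.

The set $Y$ lies in a $t$-class, and hence in some $X$ with $(t,X)$ active.
Choose this $X$ minimal. If $T_s$ did not own $X$, then $Y\subseteq X^\circ$,
and a smaller $X$ would exist. So $T_s$ owns $X$, as required.

By Lemma \ref{lem:modules}, all sets in the iteration are tight modules of a
$t$-class. Those containing a fixed element $x$ form a chain. Each member of
the chain is the least one containing some element $z$, so it can be named by
$z$. The iteration thus becomes reachability among elements, which is
definable. Hence the active pairs and the zones are definable. A zone $(t,Z)$
is above or equal to a zone $(t',Z')$ iff $Z\supseteq Z'$ and $t$ is $\bot$ or
an ancestor of $t'$.

To order the parts of $(t,X)$, it is enough to order the owners of $X$. The
sets $X\cap T_s$, where $(t,X)$ is active with at least two owners and $T_s$
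is one of them, form a laminar family. Each of these sets arises from only one
active pair, since a lower active pair that meets it is contained in it. By
Theorem \ref{thm:laminar} we can color these sets with seven colors, so that
those arising from the same pair have different colors.
\end{proof}

Let $\mathcal L$ consist of the nonempty traces $c\cap Z$, where $c$ is a cell
and $(t,Z)$ is a zone, that lie in no tight subset of $Z$. This family is
laminar. Two such traces on the same zone do not overlap, because their union
would be tight. Such a trace also does not cut a maximal tight subset $X$ of
$Z$, because it has an element outside $X$, which would then split $X$. So it
contains or misses each lower zone. Zones that are incomparable in the tree
are disjoint.

Finally, let a cell $c$ walk down from the root. At a zone $(t,Z)$, if
$c\cap Z$ lies in a maximal tight subset $X$ of $Z$, move to the first part of
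$(t,X)$ that $c$ meets. Otherwise stop. By Claim \ref{cl:zones}, the final
zone is definable from $c$. The trace of $c$ on it belongs to $\mathcal L$. By
Theorem \ref{thm:laminar} and Lemma \ref{lem:tops}, the family $\mathcal L$
has a definable choice function, which gives an element of $c$. This proves
Lemma \ref{lem:choice}, and completes the proofs of Theorems \ref{thm:forest}
and \ref{thm:main}. \qed

\paragraph{Final remarks.} With the counting-free form of Theorem
\ref{thm:laminar} from \cite{CK}, parity is used only in the two verifications
of (S6). An MSO proof of Lemma \ref{lem:owners} for our two splitting systems
would therefore place order-invariant FO in plain MSO on all graphs. We leave
this open. Vocabularies of higher arity also remain open. Passing to incidence
graphs does not settle that case, since it introduces quantifiers over sets of
tuples.

\appendix

\section{Proof of Claim \ref{cl:axioms}}

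A {\em separation} of $X$ is a partition into two nonempty parts such that no
element of either part splits the other. Equivalently, adjacency is constant
between the rows of the first part and the columns of the second, and also
between the rows of the second and the columns of the first. The values of the
two constants correspond to the three cases of Theorem \ref{thm:fgv}. So a set
with at least two elements is tight iff it has no separation. A direct check
shows that $P_7$ and $S_{1,2,3}$ are tight.

\paragraph{(S1) and (S2).} The first is immediate. A separation of the union of
two intersecting sets restricts to a separation of one of them. If $X$ is
tight, the only candidate for a separation of $X\cup\{y\}$ is $(X,\{y\})$, and
it fails if $y$ splits $X$.

\paragraph{(S3).} Let the tight sets $X$ and $Y$ overlap, and suppose that no
element of either splits the other. Since $(X\setminus Y,X\cap Y)$ is not a
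separation, some $b\in X\cap Y$ splits $X\setminus Y$. Say that $b$ is a row.
All rows of $Y$ have the same neighbors in $X\setminus Y$, so a row of
$Y\setminus X$ would split $X$. Hence all rows of $Y$ lie in $X$. A column
$c\in Y\setminus X$ does not split $X$, so it does not split
$Y\setminus\{c\}$. This gives a separation of $Y$, a contradiction.

\paragraph{(S4).} Let $X$ be tight, and let $M_1,\dots,M_l$ be its maximal
proper tight modules. They are disjoint by (S3). By Theorem \ref{thm:fgv}, each
$M_i$ contains a set $Q_i$ of four vertices that induces two disjoint edges.
Obtain $X'$ from $X$ by replacing every $M_i$ by $Q_i$.

We claim that $X'$ is tight. A separation of $X'$ that divides no $Q_i$
extends to $X$ by placing each $M_i$ with $Q_i$. Suppose that a separation
divides $Q_i$. Then each part contains one row and one column of $Q_i$, and the
two constants of the separation have the same value. Every vertex of
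$X'\setminus Q_i$ has this adjacency to a vertex of $Q_i$ in the other part,
and hence to all vertices of the module $M_i$ on the opposite side. The same
then holds for every vertex of $X\setminus M_i$, since the other $M_j$ are
modules. So $(M_i,X\setminus M_i)$ is a separation. Both cases contradict the
tightness of $X$.

Thus $X'$ contains an induced $P_7$ or $S_{1,2,3}$. This subgraph has seven
vertices, so it lies in no $M_i$. Its closure in $X$ under adding splitting
vertices is a tight module contained in no $M_i$. Hence the closure is $X$.

\paragraph{(S5).} Let $y$ split the tight set $X$, and let $X_0$ be a
seven-element tight set that generates $X$. Obtain $X_{i+1}$ from $X_i$ by
adding all elements of $X\cup\{y\}$ that split $X_i$. Let $m$ be least with
$y\in X_m$. Going backwards from $z_m=y$, we choose
$z_i\in X_i\setminus X_{i-1}$ as follows. For $i\ge2$, the vertex $z_i$ has a
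constant adjacency $s_i\in\{0,1\}$ to the opposite side of $X_{i-2}$, but it
splits $X_{i-1}$. Let $z_{i-1}\in X_{i-1}\setminus X_{i-2}$ be a vertex on the
opposite side to which $z_i$ has adjacency $1-s_i$.

If $m\le21$, then $X_0\cup\{z_1,\dots,z_{m-1}\}$ is a gadget split by $y$.
Let $m\ge22$. Consider the sets $Z_j=\{z_j,\dots,z_{m-1}\}$ for
$j\in\{m-21,m-15,m-9\}$. Each is split by $y$, so it suffices to show that
one of them is tight.

Suppose that $Z_j$ has a separation $(B,B')$ with $z_{m-1}\in B$, and let $i$
be largest with $z_i\in B'$. Since $z_{i+1}$ does not split $B'$, the vertex
$z_i$ is the only element of $B'$ on its side. It follows that $i\le j+5$.
Otherwise, as $z_i$ splits $\{z_{i-1},z_{i-3}\}$, one of these vertices, say
$z_h$, would lie in $B'$. But $z_h$ splits $\{z_{h-1},z_{h-3}\}$, which is on
the side of $z_i$ and so is contained in $B$. Furthermore, $z_i$ does not
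split $B$, so
\begin{equation}\label{eq:signs}
1-s_{i+1}=s_{i+3}=s_{i+5}=\cdots,
\end{equation}
where the indices run up to $m-1$.

If none of the three sets were tight, we would get three distinct indices
$i\le m-4$ satisfying \eqref{eq:signs}. Two of them, $i<i'$, have the same
parity. Then \eqref{eq:signs} for $i$ gives $s_{i'+1}=s_{i'+3}$, while
\eqref{eq:signs} for $i'$ gives $s_{i'+1}\neq s_{i'+3}$. This contradiction
proves (S5). \qed

\end{document}
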